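# Volume preserving polynomial automorphisms of $\mathbb C^2$ have disconnected Julia sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove that a polynomial automorphism of $\mathbb C^2$ of dynamical degree $d\ge2$ whose Jacobian has modulus 1 has a disconnected Julia set. This settles the case left open by the connectivity theory of Bedford and Smillie. The same holds if the modulus is close to 1, in terms of $d$ only.*

*The proof compares the edges of a curve with the rings which it crosses. For an unstably connected map we construct a ray through every point which escapes in both directions of time. The comparison along this ray gives a sharp inequality at the tangencies of the two Green foliations, and volume preserving maps violate it.*

*We also extend Przytycki's accessibility theorem to unstably connected maps: for every ergodic measure with a positive Lyapunov exponent, almost every point is the landing point of an external ray.*

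## Introduction.

Let $f$ be a polynomial automorphism of $\mathbb C^2$ of dynamical degree $d\ge2$. Its Jacobian is a constant $\delta\ne0$. By [FM] we may assume, after a conjugation, that $f$ is a composition of Hénon maps. The Green functions
$$G^\pm=\lim_{n\to\infty}d^{-n}\log^+\|f^{\pm n}\|$$
are continuous and satisfy $G^\pm\circ f=d^{\pm1}G^\pm$. Put
$$K^\pm=\{G^\pm=0\},\quad U^\pm=\mathbb C^2\setminus K^\pm,\quad J^\pm=\partial K^\pm,\quad K=K^+\cap K^- .$$
The *Julia set* is $J=J^+\cap J^-$. The function $G^\pm$ is pluriharmonic on $U^\pm$, and $\max(G^+,G^-)$ is proper. In a sector near infinity $G^+=\log|\varphi^+|$, where $\varphi^+$ is the Böttcher function. See [HO], [BS1].

The map $f$ is *unstably connected* if, for some saddle periodic point $p$, some component of $W^u(p)\cap U^+$ is simply connected. We use the following results of [BS6].

**Connectivity Theorem** (Bedford and Smillie).

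1. *$J$ is connected if and only if $f$ or $f^{-1}$ is unstably connected.*
2. *If $f$ is unstably connected, then $J^-\cap U^+$ carries an $f$-invariant lamination by Riemann surfaces. The function $\varphi^+$ extends continuously to this set, with $\log|\varphi^+|=G^+$ and $\varphi^+\circ f=(\varphi^+)^d$. On each leaf it is a holomorphic universal covering of $\{|t|>1\}$.*
3. *The positive Lyapunov exponent of the measure of maximal entropy is at least $\log d$. Equality holds if and only if $f$ is unstably connected.*

Bedford and Smillie deduced that an unstably connected map has $|\delta|\le1$. Examples with small $\delta$ come from perturbing hyperbolic polynomials with connected Julia sets. This leaves the question whether $J$ can be connected when $|\delta|=1$. For hyperbolic maps it cannot, by an observation of Buzzard, see [Du]. To our knowledge the general case has remained open. We shall prove the following.

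**Theorem A.** *For every $d\ge2$ there exists $\theta(d)<1$ such that every unstably connected map of dynamical degree $d$ satisfies $|\delta|\le\theta(d)$. Hence $J$ is disconnected whenever $\theta(d)<|\delta|<1/\theta(d)$, and in particular whenever $f$ preserves volume.*

Let $\chi^+>0>\chi^-$ be the exponents of the measure of maximal entropy $\mu$. Its dimension is $(1/\chi^++1/|\chi^-|)\log d$ by Young's formula, see [BLS]. So part 3 above, applied to $f$ and $f^{-1}$, gives

**Corollary 0.1.** *If $|\delta|=1$, then $\chi^+=-\chi^->\log d$. For every $f$, whatever its Jacobian, $\mu$ has Hausdorff dimension less than 2.*

The method resembles Przytycki's proof [P] that typical points $q$ in the boundary of a completely invariant basin are accessible. He takes a curve passing near $f^n(q)$ and pulls it back by $f^n$. The curve is divided into *edges* by the dynamics in the basin, and a neighbourhood of $q$ is divided into *rings* by the dynamics along the orbit of $q$. A comparison of the two counts, uniform in $n$, lets him pass to a limit curve.

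For us the edges are cut out by the levels $G^+=d^{-n}$. In the next theorem the rings are the sets $\{d^{-k-1}<G^-\le d^{-k}\}$, which surround $K^-$ rather than a point. Write $H=\{\operatorname{Re}\zeta>0\}$.

**Theorem B.** *Let $f$ be unstably connected and $z\in U^+\cap U^-$. Then there is a holomorphic map $\ell:H\to U^+\cap U^-$ with $\ell(G^+(z))=z$ and $G^+(\ell(\zeta))=\operatorname{Re}\zeta$. The function $u=G^-\circ\ell$ satisfies*
$$|\nabla u(\zeta)|\le u(\zeta)/\operatorname{Re}\zeta. \tag{0.1}$$
*In particular, if $\partial G^-=\kappa\,\partial G^+$ at $z$ for some $\kappa\in\mathbb C$, then*
$$|\kappa|\le G^-(z)/G^+(z). \tag{0.2}$$

By (0.1), one edge of the ray $\ell((0,\infty))$ advances by at most the width of one ring. Here Harnack's inequality gives the exact constant which Theorem A needs. The pigeonhole argument of [P] gives the next result, which is not needed for Theorem A. An *external ray* is a lift by $\varphi^+$ of a radial line to a leaf of $J^-\cap U^+$.

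**Theorem C.** *Let $f$ be unstably connected, and let $\nu$ be an ergodic invariant probability measure with a positive Lyapunov exponent. Then $\nu$-almost every point is the landing point of an external ray. Moreover, $\nu$ is the image under the landing map of an invariant probability measure on the space of external rays.*

For $\nu=\mu$ this is in [BS6]. For hyperbolic maps all rays land [BS7].

**Remark 0.2.** The tangencies in (0.2) form Hubbard's critical locus. Lyubich and Robertson [LR] studied it for small Jacobians and used its expansion at infinity to prove a rigidity theorem. Combining Słodkowski's theorem with Harnack's inequality is a device known from Astala's work [A]. Extensions of holomorphic motions were applied to Hénon maps in [BV].

**Remark 0.3.** The constant $\theta(d)$ comes from compactness, and we give no numerical value for it.

Theorem B is proved in Section 1. Section 2 reduces Theorem A to a statement about monomial maps, which is proved in Section 3. Section 4 contains the proof of Theorem C.

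## Section 1. Rays through escaping points.

By [FM] we can write $f=f_m\circ\dots\circ f_1$ with $f_n(x,y)=(y,p_n(y)-\delta_nx)$. Here $p_n$ is monic and centered of degree $d_n\ge2$. Then $d=\prod d_n$ and $\delta=\prod\delta_n$. Extend these data periodically to $n\in\mathbb Z$. Identify the point $(x_0,x_1)$ with the sequence $(x_n)_{n\in\mathbb Z}$ satisfying
$$x_{n+1}+\delta_nx_{n-1}=p_n(x_n). \tag{1.1}$$

For large $R$ put $V_n^\pm=\{|x_n|>\max(|x_{n\mp1}|,R)\}$. On these sets the Böttcher functions are given, with principal roots, by
$$\varphi_n^+=x_n\prod_{k\ge n}\Big(\frac{x_{k+1}}{x_k^{d_k}}\Big)^{1/(d_n\cdots d_k)},\qquad
\varphi_n^-=x_n\prod_{k\le n}\Big(\frac{\delta_kx_{k-1}}{x_k^{d_k}}\Big)^{1/(d_k\cdots d_n)} .$$
Thus $\varphi^+=\varphi_1^+$, $\ \varphi_{n+1}^+=(\varphi_n^+)^{d_n}$ and $\delta_n\varphi_{n-1}^-=(\varphi_n^-)^{d_n}$.

Let $M\ge1$ bound the roots of all $p_k$. By (1.1) we can take $R$ to be a constant multiple of $M$, and
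$$\varphi_n^\pm/x_n=1+O(M/|x_n|)\quad\text{on }V_n^\pm. \tag{1.2}$$
The constants depend only on $d$ and on a bound for the numbers $|\delta_k|^{\pm1}$. For fixed $f$, since $p_n$ is centered,
$$\varphi_n^\pm/x_n=1+O(|x_n|^{-2})\quad\text{if }x_{n\mp1}\text{ stays bounded}. \tag{1.3}$$

Let $(c_n)$ be the periodic real solution of $d_nc_n=c_{n-1}-\log|\delta_n|$. Summing over a period gives
$$\sum_{n=1}^m(d_n-1)c_n=-\log|\delta|. \tag{1.4}$$
The functions
$$G_n^+=\log|\varphi_n^+|,\qquad G_n^-=\log|\varphi_n^-|+c_n$$
satisfy $G^\pm_{n\pm1}=d_nG_n^\pm$ and $G_n^\pm=\log|x_n|+O(1)$. So they are positive constant multiples of $G^\pm$. Inequality (0.2) is unaffected if $G^\pm$ are replaced by such multiples.

**Proof of Theorem B.** Put $s=x_0/x_1$ and, for large $\rho$,
$$W=\{z\in V_1^+:\ G^+>\rho,\ |s|<1/2\}.$$
By (1.2), $(\varphi^+,s)$ maps $W$ biholomorphically onto $\{|t|>e^\rho\}\times\{|s|<1/2\}$. Every forward orbit in $U^+$ eventually stays in $W$. Points of large norm with $|x_0|\ge|x_1|/4$ escape backwards. So, for $\rho$ large,
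$$J^-\cap\{G^+>\rho\}\subset W\cap\{|s|<1/4\}.$$

Let $H_\rho=\{\operatorname{Re}\zeta>\rho\}$, and let $\pi:H_\rho\times\{|s|<1/2\}\to W$ be the covering given by $\varphi^+=e^\zeta$. By part 2 of the Connectivity Theorem, $\pi^{-1}(J^-)$ is a union of pairwise disjoint graphs of holomorphic functions $s(\zeta)$ defined on all of $H_\rho$. Add the constant functions with $|s|\ge1/2$. We obtain a holomorphic motion of a subset of $\mathbb C$ over $H_\rho$.

Słodkowski's theorem [S] says that a holomorphic motion of any subset of $\mathbb C$ over a disc extends to a holomorphic motion of $\mathbb C$. So $H_\rho\times\mathbb C$ is filled by a continuous family of disjoint holomorphic graphs which includes the given ones. Each new graph lies in $\{|s|<1/2\}$ and misses $\pi^{-1}(J^-)$.

Put $a=G^+(z)$. For large $n$ write $f^n(z)=\pi(\zeta_n,s_n)$, so that $\operatorname{Re}\zeta_n=d^na$. The graph through $(\zeta_n,s_n)$ gives a holomorphic map $\Gamma_n:H_\rho\to W\setminus J^-$. Its image is connected and meets $U^-$, so it lies in $U^-$. Pull it back:
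$$\ell_n(\zeta)=f^{-n}\big(\Gamma_n(d^n\zeta+i\operatorname{Im}\zeta_n)\big),\qquad \operatorname{Re}\zeta>\rho d^{-n}.$$
Then $\ell_n(a)=z$ and $G^+\circ\ell_n=\operatorname{Re}\zeta$.

The functions $G^-\circ\ell_n$ are positive and harmonic, and they all equal $G^-(z)$ at $a$. By Harnack's inequality they are bounded above and away from zero on compact subsets of $H$, uniformly for large $n$. In other words, a given number of edges crosses a bounded number of rings, independently of $n$. Since $\max(G^+,G^-)$ is proper, a subsequence of $(\ell_n)$ converges to a map $\ell$ as required.

Inequality (0.1) holds for every positive harmonic function on $H$, by the Schwarz lemma. If $\partial G^-=\kappa\,\partial G^+$ at $z$, then $|\nabla u(a)|=|\kappa|$. This gives (0.2). ♣

## Section 2. Tangencies near infinity and Theorem A.

Fix $n$, and fix $r>2$ larger than the moduli of the critical points of $p_n$. Use
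$$t=\varphi_{n+1}^+,\qquad y=x_n$$
as coordinates in the region where $|y|<r$ and $|t|$ is large. There $x_{n+1}=t+O(1/t)$. By (1.1) and (1.3) the region lies in $V^-_{n-1}$, and
$$\varphi_{n-1}^-=-\delta_n^{-1}\,t\,e^{g(t,y)},\qquad g(t,y)=-\frac{p_n(y)}t+O(t^{-2}). \tag{2.1}$$
The function $tg$ is holomorphic in $(1/t,y)$, including at $1/t=0$. We have
$$G_{n+1}^+=\log|t|,\qquad G_{n-1}^-=\log|t|+\operatorname{Re}g+d_nc_n .$$
So the tangencies are the zeros of $g_y$, and (0.2) becomes
$$g_y=0\quad\Longrightarrow\quad|1+tg_t|\le1+\frac{\operatorname{Re}g+d_nc_n}{\log|t|}. \tag{2.2}$$

**Lemma 2.1.** *Suppose that (2.2) holds for every $n$ and all large $|t|$. Then all $c_n\ge0$, and $|\delta|\le1$. If $|\delta|=1$, then the following holds:*

$(*)$ *For every $n$ we have $|\delta_n|=1$ and $p_n(y)=y^{d_n}$, and for all large $t$ the function $g(t,\cdot)$ has a multiple zero $y(t)$, with $y(t)\to0$ as $t\to\infty$.*

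**Proof.** Let $c$ be a critical point of $p_n$. The analytic curve $\{tg_y=0\}$ passes through $(1/t,y)=(0,c)$ and does not contain the line $1/t=0$. Parametrize any of its branches at this point by $t=v^{-h}$, $y=y(v)$, with $h\ge1$ an integer and $v$ near $0$.

Let $\gamma(v)$ be the value of $g$ on the branch. It is holomorphic, and $\gamma(0)=0$. Since $g_y=0$ on the branch, $tg_t=-v\gamma'(v)/h$. Hence
$$\Big|1-\frac{v\gamma'(v)}h\Big|\le1+\frac{\operatorname{Re}\gamma(v)+d_nc_n}{h\log(1/|v|)}. \tag{2.3}$$
The left side is $1+O(v)$, so $c_n\ge0$. By (1.4), $|\delta|\le1$.

Suppose that $|\delta|=1$. Then all $c_n$ vanish by (1.4), and so all $|\delta_n|=1$. Suppose that $\gamma(v)=\alpha v^l+\dots$ with $\alpha\ne0$. Choose $v$ small with $\alpha v^l<0$. Then the left side of (2.3) exceeds 1 and the right side is less than 1. Therefore $\gamma\equiv0$ on every branch.

By (2.1) it follows that $p_n(c)=0$. A polynomial which vanishes at all its critical points has only one root. As $p_n$ is centered, $p_n=y^{d_n}$. On the branches through $(0,0)$ we have $g=g_y=0$, which gives $y(t)$. ♣

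**Proposition 2.2.** *No map satisfies $(*)$.*

We prove this in Section 3.

**Proof of Theorem A.** By Theorem B and Lemma 2.1, unstably connected maps have $|\delta|\le1$ and $c_n\ge0$. Suppose that there is a sequence of such maps of degree $d$ with $|\delta|\to1$. We may assume that $m$ and $d_1,\dots,d_m$ are the same for all of them. By (1.4) all $c_n\to0$, so all $|\delta_n|\to1$. Let $M$ be the largest modulus of a root of $p_1,\dots,p_m$. After passing to a subsequence there are two possibilities.

*1. $M\to\infty$.* We may assume that $M$ is attained by $p_n$ for a fixed $n$, and that $M^{-d_n}p_n(MY)\to P(Y)$. The polynomial $P$ is monic and centered and has a root of modulus 1. So it has a critical point $c$ with $P(c)\ne0$.

Put $x_{n+1}=M^{d_n}X$ and $x_n=MY$, with $(X,Y)$ near $(2P(c),c)$. By (1.1) and (1.2), uniformly near this point,
$$M^{-d_n}\varphi_{n+1}^+\to X,\qquad \delta_nM^{-d_n}\varphi_{n-1}^-\to P(Y)-X .$$
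Thus $2\partial G_{n+1}^+\to dX/X$ and $2\partial G_{n-1}^-\to d(X-P)/(X-P)$.

The wedge product of the two limit forms has an isolated zero at $Y=c$ on the line $X=2P(c)$. By Hurwitz's theorem there are tangencies converging to $(2P(c),c)$. At them $\kappa$ tends to $X/(X-P(c))=2$. But $G_{n+1}^+$ and $G_{n-1}^-$ both equal $d_n\log M+O(1)$, so their ratio tends to 1. This contradicts (0.2).

*2. The coefficients converge.* The limit map has $|\delta|=1$. By Lemma 2.1 and Proposition 2.2 it violates (2.2), for some $n$, at points with $|t|$ arbitrarily large. Fix such a point with $|t|$ so large that $g_y(t,\cdot)\not\equiv0$ and that the coordinates $(t,y)$ are valid for all nearby maps.

Both $g$ and $c_n$ depend continuously on the coefficients. By Hurwitz's theorem the zero of $g_y$ persists, so all nearby maps violate (2.2). This again contradicts Theorem B.

So $\theta(d)$ exists. Apply this to $f$ and $f^{-1}$ and use part 1 of the Connectivity Theorem to get the assertion about $J$. ♣

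## Section 3. Monomial maps.

**Proof of Proposition 2.2.** Assume $(*)$. We work at the index $n=0$. The conclusions then hold at every index, by shifting. Estimates are for $t\to\infty$, uniformly in $|y|\le1$.

Let $x_1=X^+(t,y)$ be the large solution of $\varphi_1^+=t$ with $x_0=y$. Define $x_{-1}=X^-(t,y)$ in the same way by $\varphi_{-1}^-=t$. Put
$$A(t,y)=X^+(t,y)+\delta_0X^-(-t/\delta_0,y).$$
By (1.1) and (2.1),
$$A-y^{d_0}=\delta_0\big[X^-(-t/\delta_0,y)-X^-(-te^g/\delta_0,y)\big],$$
which is a holomorphic multiple of $g$. So at $y=y(t)$ we have
$$A=y^{d_0},\qquad A_y=d_0y^{d_0-1}. \tag{3.1}$$

To expand $A$, consider the forward half-orbit with $x_1=X^+(t,y)$ and the backward half-orbit with $x_{-1}=X^-(-t/\delta_0,y)$. Both have $x_0=y$.

For the forward half-orbit put $D_0=0$, $D_1=1$ and $D_{k+1}=d_kD_k$ for $k\ge1$. Write $x_k=t^{D_k}u_k$.

For the backward half-orbit put $d_k'=d_{-k}$, and define $D_k'$ from $d_k'$ in the same way. Write $x_{-k}=b_kt^{D_k'}u_k'$, where
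$$b_0=1,\qquad b_1=-1/\delta_0,\qquad b_{k+1}=b_k^{d_k'}/\delta_{-k}\quad(k\ge1). \tag{3.2}$$

Then $u_0=u_0'=y$ and
$$A=t(u_1-u_1').$$
For $k\ge1$ we have $\varphi_k^+=t^{D_k}$ and $\varphi^-_{-k}=b_kt^{D_k'}$. So $u_k,u_k'\to1$ uniformly in $k\ge1$, by (1.2). Equation (1.1) becomes
$$u_k^{d_k}=u_{k+1}+\varepsilon_ku_{k-1},\qquad \varepsilon_k=\eta_kt^{-e_k},\quad e_k=D_{k+1}-D_{k-1}\qquad(k\ge1), \tag{3.3}$$
and the same holds with primes. The coefficients
$$\eta_k=\delta_k,\qquad \eta_k'=\frac{b_{k-1}}{\delta_{-k}b_{k+1}}$$
have modulus 1. The exponents $e_k$ increase strictly, with $e_1=d_1$ and $e_2=d_1d_2-1$.

By (3.3), $|u_k-1|\le\frac23(|u_{k+1}-1|+2|\varepsilon_k|)$ for large $t$. Iterating gives $|u_k-1|\le4|\varepsilon_k|$. Substituting this back in (3.3), we get
$$u_1=1+\frac{\varepsilon_1y}{d_1}+O(t^{1-2d_1}),\qquad u_k=1+\frac{\varepsilon_k}{d_k}(1+o(1))\quad(k\ge2), \tag{3.4}$$
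and the same with primes.

We claim that $(d_k,\eta_k)\ne(d_k',\eta_k')$ for some $k\ge1$. Otherwise $b_{k+1}/b_{k-1}=1/(\delta_k\delta_{-k})$ is periodic in $k\ge1$, with the even period $N=2m$. Then $b_{jN}=B^j$ and $b_{jN+1}=b_1C^j$ for some $B,C\ne0$. Relation (3.2) at $k=jN$ gives $(B^{d_0}/C)^j=-1$. This cannot hold for both $j=1$ and $j=2$.

Let $k$ be the least index with $(d_k,\eta_k)\ne(d_k',\eta_k')$.

*Step 1: $k=1$.* Suppose that $k\ge2$, and put $\Delta_j=u_j-u_j'$. If $d_k\ne d_k'$, then $e_k\ne e_k'$. Otherwise $\eta_k\ne\eta_k'$. In both cases (3.4) gives $\Delta_k=\alpha t^{-l}(1+o(1))$ with $\alpha\ne0$ and $l=\min(e_k,e_k')$.

For $1\le j<k$, subtracting the two versions of (3.3) gives
$$(d_j+o(1))\Delta_j=\Delta_{j+1}+\varepsilon_j\Delta_{j-1}.$$
Since $\Delta_0=0$, induction yields $\Delta_{j+1}=(d_j+o(1))\Delta_j$. Hence $A=\alpha't^{1-l}(1+o(1))$ with $\alpha'\ne0$. By Cauchy's estimate $A_y/A\to0$ on $|y|\le1/2$. But (3.1) gives $yA_y/A=d_0$, a contradiction.

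*Step 2: $d_0=2$.* Put $l=\min(d_1,d_1')$ and $w=t^{1-l}$. Since $k=1$, (3.4) gives
$$A=\beta wy+O(w^2),\qquad \beta\ne0 .$$
So $A_y=\beta w+O(w^2)$ on $|y|\le1/2$. By (3.1), $d_0A=yA_y$ at $y(t)$, whence $y(t)=O(w)$. Also $d_0y(t)^{d_0-1}=\beta w(1+o(1))$. This is possible only if $d_0=2$.

Steps 1 and 2 apply at every index. So all $d_n=2$. Since $\eta_1=\delta_1$ and $\eta_1'=\delta_0^2$, Step 1 also shows that
$$q_n:=\delta_{n+1}/\delta_n^2\ne1\quad\text{for all }n .$$

*Step 3: the quadratic case.* Now $(e_1,e_2,e_3,e_4)=(2,3,6,12)$ and $y(t)=O(1/t)$. Put $y=Y/t$ and $\tau=t^{-3}$. For bounded $Y$, equations (3.3) read
$$u_1^2=u_2+\eta_1Y\tau,\qquad u_2^2=u_3+\eta_2\tau u_1,\qquad u_3=1+\tfrac12\eta_3\tau^2+O(\tau^3).$$
They give
$$u_1=1+\Big(\frac{\eta_1Y}2+\frac{\eta_2}4\Big)\tau+\Big(\frac{\eta_3}8-\frac{\eta_1^2Y^2}8-\frac{\eta_2^2}{32}\Big)\tau^2+O(\tau^3),$$
and the same with primes. Thus $t^2(A-y^2)=F_0(Y)+\tau F_1(Y)+O(\tau^2)$, where
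$$F_0=-Y^2+\frac{\eta_1-\eta_1'}2Y+\frac{\eta_2-\eta_2'}4,$$
$$8F_1=\eta_3-\eta_3'-(\eta_1^2-\eta_1'^2)Y^2-\frac{\eta_2^2-\eta_2'^2}4 .$$

The second equation of (3.1) gives $Y=Y_0+O(\tau)$, where $Y_0=(\eta_1-\eta_1')/4$ is the critical point of $F_0$. The first equation then gives
$$F_0(Y_0)=0,\qquad F_1(Y_0)=0. \tag{3.5}$$

By (3.2), $\eta_2'=-\delta_0^3\delta_{-1}^2$ and $\eta_3'=\delta_0^6\delta_{-1}^3\delta_{-2}^2$. So $F_0(Y_0)=0$ means
$$(\delta_1-\delta_0^2)^2+4\delta_2+4\delta_0^3\delta_{-1}^2=0 .$$
Divide by $\delta_1\delta_0^2$ and shift the index. Since $|q_n|=1$, we obtain
$$4\,\big(q_nq_{n+1}+\overline{q_{n-1}q_n}\big)=2-2\operatorname{Re}q_n>0\quad\text{for all }n. \tag{3.6}$$

Two numbers of modulus 1 with a positive sum are conjugate. So $q_nq_{n+1}$ does not depend on $n$, and by (3.6) neither does $\operatorname{Re}q_n$. If $q_{n+1}=\bar q_n$, the left side of (3.6) equals 8, which is impossible. Hence all $q_n$ equal one number $q$. For $\xi=q+1/q$, equation (3.6) becomes
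$$4\xi^2+\xi-10=0. \tag{3.7}$$
In particular $\xi$ is irrational and $q\ne\pm1$.

We now have
$$(\eta_1,\eta_2,\eta_3)=(q\delta_0^2,\ q^3\delta_0^4,\ q^7\delta_0^8),\qquad(\eta_1',\eta_2',\eta_3')=(\delta_0^2,\ -q^{-1}\delta_0^4,\ q^{-3}\delta_0^8).$$
So $F_1(Y_0)=0$ means
$$(q^5-q^{-5})-\tfrac1{16}(q-q^{-1})(\xi-2)-\tfrac14(q^4-q^{-4})=0 .$$
Dividing by $(q-q^{-1})/16$ we get
$$0=16\xi^4-4\xi^3-48\xi^2+7\xi+18=(4\xi^2+\xi-10)\big(4\xi^2-2\xi-\tfrac32\big)+3-\tfrac{23}2\xi .$$
With (3.7) this gives $\xi=6/23$, which is rational. This contradiction proves Proposition 2.2 and completes the proof of Theorem A. ♣

## Section 4. Accessibility of typical points.

Let $f$ be unstably connected. Then $|\delta|<1$, so $K^-$ has empty interior [FM] and $K^-=J^-$.

The space of external rays is the compact set $\Omega=J^-\cap\{G^+=1\}$. For $\omega\in\Omega$ let $\ell_\omega:H\to J^-$ be the parametrization of the leaf through $\omega$ with
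$$\ell_\omega(1)=\omega,\qquad\varphi^+(\ell_\omega(\zeta))=\varphi^+(\omega)e^{\zeta-1}.$$
It depends continuously on $\omega$. The ray is $\ell_\omega((0,\infty))$, and its vertices are the points $\ell_\omega(d^{-i})$. The formula $f(\ell_\omega(\zeta))=\ell_{\sigma\omega}(d\zeta)$ defines a homeomorphism $\sigma$ of $\Omega$.

Let $\nu$ be as in Theorem C, with exponent $\chi>0$. It is supported in $K$, and its other exponent is negative. We use the following facts from Pesin theory, see [BLS]. For $\nu$-almost every $x$, the set $W^u(x)$ of points whose backward orbits approach that of $x$ exponentially is the image of an injective holomorphic immersion $\psi_x:\mathbb C\to K^-$. It depends measurably on $x$, and
$$\psi_x(0)=x,\quad\|\psi_x'(0)\|=1,\quad f(\psi_x(w))=\psi_{f(x)}(\lambda_xw),\quad\int\log|\lambda_x|\,d\nu=\chi .$$
A set on which the backward convergence is uniformly exponential is mapped by some $f^{-n}$ into the local unstable disc of $f^{-n}(x)$.

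Put $K_x=\psi_x^{-1}(K^+)$. By Liouville's theorem $K_x\ne\mathbb C$. The finite number $\operatorname{dist}(0,\mathbb C\setminus K_x)$ is multiplied by $|\lambda_x|$ when $x$ is replaced by $f(x)$. By Poincaré recurrence it vanishes almost everywhere. Thus $0\in\partial K_x$.

**Lemma 4.1.** *For almost every $x$, a leaf $\ell_\omega(H)$ which meets $W^u(x)$ lies in $W^u(x)$, and $\psi_x^{-1}\circ\ell_\omega:H\to\mathbb C\setminus K_x$ is univalent.*

**Proof.** After iterating, we may assume that the common point lies in the set $W$ of Section 1. Take a small disc in $W^u(x)$ around it. Suppose that the disc is not contained in the leaf. By Hurwitz's theorem it then meets all nearby graphs of the extended motion. Some of them miss $J^-$, because $J^-$ has empty interior. But the disc lies in $J^-$. So it lies in the leaf.

It follows that the maps $f^{-n}\circ\ell_\omega-f^{-n}(x)$ tend to zero exponentially on a disc in $H$. They are locally uniformly bounded on $H$, since $G^-=0$ and $G^+\le\operatorname{Re}\zeta$ at $f^{-n}(\ell_\omega(\zeta))$. By the two constants theorem the convergence is exponential on every compact subset of $H$. So $\psi_x^{-1}\circ\ell_\omega$ is defined and holomorphic on $H$. It is injective because $\ell_\omega$ is. ♣

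For such a leaf write $w(t)=\psi_x^{-1}(\ell_\omega(t))$, $t>0$. Koebe's theorem gives
$$t|w'(t)|\le2\operatorname{dist}(w(t),K_x)\le2|w(t)|. \tag{4.1}$$
Put $w_i=w(d^{-i})$ and $r_i=-\log|w_i|$. Integrating (4.1), we obtain
$$|r_{i+1}-r_i|\le2\log d,\qquad |w_{i+l}-w_i|\le d^{2l}\operatorname{dist}(w_i,K_x)\quad(l\ge0). \tag{4.2}$$

**Proof of Theorem C.** Fix $a$ larger than $2\log d$ and than $\sup_x|\log|\lambda_x||$. Fix an integer $L\ge16a/\chi$, and put $\epsilon=(1-e^{-a})e^{-a}d^{-2L}$. By Lusin's theorem there are a compact set $P$ with $\nu(P)>1-\chi/(16a)$ and an integer $N$ such that:

1. $\psi_x$ depends continuously on $x\in P$;
2. for $x\in P$, the function $G^+\circ\psi_x$ takes the value $d^{-N}$ in the unit disc;
3. for $x\in P$, we have $d^{-N}\le G^+\circ\psi_x\le d^N$ on the compact set $\{|w|\le e^a,\ \operatorname{dist}(w,K_x)\ge\epsilon\}$.

Then the set
$$Z=\big\{(\omega,x)\in\Omega\times P:\ \ell_\omega(d^{-i})\in\psi_x(\{|w|\le e^a\})\text{ for some integer }|i|\le N\big\}$$
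is compact.

Fix a $\nu$-typical point $x$, and put $S_n=\sum_{l<n}\log|\lambda_{f^l(x)}|$. Let $n_j$ be the first $n$ with $S_n\ge ja$. These times increase strictly, $S_{n_j}<(j+1)a$, and $n_j/j\to a/\chi$. The rings are now the sets $\{ja\le-\log|w|<(j+1)a\}$ in $W^u(x)$.

Take a large $k$ with $f^{n_k}(x)\in P$. Pull back by $f^{n_k}$ the point given by condition 2. We get a ray $\omega_k$ in $W^u(x)$ with $r_{n_k+N}\ge ka$. For $j\le k$ let $i_j$ be the first $i\ge0$ with $r_i\ge ja$. Then
$$i_k\le n_k+N\le2ak/\chi .$$
Since $G^+(\psi_x(w_0))=1$, the number $r_0$ is bounded above independently of $k$. So $r_{i_j}<(j+1)a$ for all $j\ge j_0$, where $j_0$ depends only on $x$.

Now count as in [P]. The sum of $i_{j+2}-i_j$ over $j\le k-2$ is at most $2i_k$. So $i_{j+2}-i_j>L$ for at most $k/4$ indices $j$. Also $f^{n_j}(x)\notin P$ for at most $k/8$ indices. For large $k$ there remain at least $k/2$ indices $j\in[j_0,k-2]$.

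For each remaining $j$ we have $|w_{i_{j+2}}|\le e^{-a}|w_{i_j}|$. So (4.2) gives
$$\operatorname{dist}(w_{i_j},K_x)\ge(1-e^{-a})d^{-2L}|w_{i_j}| .$$
In the coordinate of $W^u(f^{n_j}(x))$, the image of $w_{i_j}$ under $f^{n_j}$ has modulus between $e^{-a}$ and $e^a$. Hence its distance from $K_{f^{n_j}(x)}$ is at least $\epsilon$. The value of $G^+$ there is $d^{n_j-i_j}$, so condition 3 gives $|n_j-i_j|\le N$. Therefore
$$(\sigma^{n_j}\omega_k,f^{n_j}(x))\in Z .$$

Consider the uniform measures on the first $n_k$ points of the $(\sigma\times f)$-orbits of $(\omega_k,x)$. Any limit of them is invariant, projects to $\nu$, and gives $Z$ mass at least $\chi/(4a)$. Since $\nu$ is ergodic, some ergodic component $\hat\nu$ of this limit projects to $\nu$ and has $\hat\nu(Z)>0$.

For $\hat\nu$-almost every $(\omega,x)$, the times $t_l$ of visits to $Z$ satisfy $t_{l+1}/t_l\to1$. By Lemma 4.1 the ray $\omega$ lies in $W^u(x)$. For each $l$ we have $r_{t_l+i}\ge S_{t_l}-a$ for some $|i|\le N$. By (4.2), $\liminf_{i\to\infty} r_i/i\ge\chi$. By (4.1), $w(t)\to0$ as $t\to0$. Thus the ray $\omega$ lands at $x$, and the projection of $\hat\nu$ to $\Omega$ is the required measure. ♣
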